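# Sharper multiplicity bounds for F-pure rings and complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huneke and Watanabe proved that an F-pure local ring of dimension $d$ and embedding dimension $v$ has multiplicity at most $\binom vd$. For every singular F-pure ring we improve this by the factor $\frac{\tau+1}{v-d+1}\le 1$, where $\tau$ is the Cohen–Macaulay type in codimension one. The new bound is sharp. For excellent normal rings it reads $\frac2d\binom v{d-1}$, and we prove the same bound for log canonical singularities. We classify the rings attaining $\binom vd$, answering a question of Huneke and Watanabe. We also prove the Huneke–Mustaţă–Takagi–Watanabe conjecture on F-thresholds. This gives much smaller bounds for complete intersections, including Watanabe's conjectured bound $2^{d-1}$ for rational ones.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a Noetherian local ring of dimension $d\ge1$, embedding dimension $v$ and multiplicity $e=e(R)$. Put $c=v-d$. In characteristic $p$, the letter $q$ denotes a power of $p$.

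### Known results

Huneke and Watanabe [HW, Theorem 3.1] proved
$$e\le\binom vd\ \text{ if $R$ is F-pure},\qquad e\le\binom{v-1}{d-1}\ \text{ if $R$ is F-rational or a rational singularity}.$$
For Gorenstein rings they gave bounds of order $v^{\lfloor d/2\rfloor}$ or smaller [HW, Theorem 5.1]. The best related results that I know are the following.

* The bound $\binom vd$ holds for generalized Cohen–Macaulay F-injective rings (Katzman–Zhang [KZ]) and for Du Bois singularities (Park [Pa]; see also Ma–McDonald–R.G.–Schwede [MMRS]).
* If $R$ is F-finite and F-pure and $b=\operatorname{fpt}(\mathfrak m)$, then $e\le\binom{c+\lceil d-b\rceil}{c}$ (De Stefani–Núñez-Betancourt–Smirnov [DNS]). This rests on [TW, Proposition 2.6], which also allows $\lfloor d-b\rfloor$.
* For complex klt singularities and minimal log canonical centers, Han [Ha] obtained much smaller bounds by estimating the first normal Hilbert coefficient. These rings are normal and Cohen–Macaulay.
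* Watanabe conjectured that a canonical (equivalently, rational) complete intersection singularity has $e\le2^{d-1}$. Shibata [Sh] proved this for $d\le32$. It follows in general from [HMTW, Conjecture 5.1]. That conjecture was known in special cases, notably for powers of a regular system of parameters [HMTW] and for homogeneous systems of parameters in graded rings [HTW].

### New results

For F-pure $R$, put
$$\tau=\max\{\operatorname{type}\widehat R_P:\ \dim\widehat R/P=d-1\}.$$
These localizations are reduced of dimension at most one, hence Cohen–Macaulay. If $R$ is excellent, one may use $R$ in place of $\widehat R$. So $\tau=1$ for excellent rings that are normal, or merely Gorenstein in codimension one. Let $b=\operatorname{fpt}(\mathfrak m)\ge0$; its definition is recalled in §2.

**Theorem A.** *Let $R$ be an F-pure local ring that is not regular. Then $1\le\tau\le c$ and*
$$e\ \le\ \frac{\tau+1}{c+1}\binom vd\ =\ \frac{\tau+1}{d}\binom v{d-1}.\tag{1}$$
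*For all $d\ge2$ and $\tau\ge1$, equality is attained for infinitely many $v$. Moreover, if $d\geq2$, then*
$$\Big(n-\frac{\tau}{\tau+1}(d-b)\Big)\,e\ \le\ \binom{c+n}{c+1}\tag{2}$$
*for every positive integer $n>d-b-1$, and for every positive integer $n$ if $R$ is Cohen–Macaulay.*

Thus (1) implies the Huneke–Watanabe bound. For normal rings it lowers the order of growth from $v^d$ to $v^{d-1}$, with no Cohen–Macaulay hypothesis. Taking $n=\lceil d-b\rceil$ in (2) improves the bound of [DNS] by the same factor $\frac{\tau+1}{c+1}$.

If $R$ is Cohen–Macaulay with $\tau=1$, for example F-finite and strongly F-regular, then $n=\lfloor d/2\rfloor+1$ gives
$$e\le\binom{v-r+1}{r}\quad(d=2r),\qquad e\le2\binom{v-r}{r}\quad(d=2r+1).$$
These have the same leading terms in $v$ as the bounds of [HW] for Gorenstein F-pure rings.

**Theorem B.** *Let $(X,\Delta)$ be a complex log canonical pair of dimension $d\ge2$, and let $R$ be the local ring of a closed point. Then $e\le\frac2d\binom v{d-1}$.*

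The next theorem answers the question in [HW, Remark 4.2(1)]. The case $d=1$ is due to Goto and Watanabe [GW].

**Theorem C.** *Let $R$ be complete and F-pure, with $k$ algebraically closed and $v\ge d+2$. Then $e=\binom vd$ if and only if*
$$R\cong k[[z_1,\dots,z_v]]/(\text{all squarefree monomials of degree }d+1).$$

For complete intersections we improve both parts of the Huneke–Watanabe theorem.

**Theorem D.** *Let $R$ be an excellent local complete intersection with $c\ge1$, either of characteristic $p$ or essentially of finite type over a field of characteristic $0$.*

1. *If $R$ is F-rational or a rational singularity, then $e\le\big(\frac{v-1}{c}\big)^c\le2^{d-1}$.*
2. *If $R$ is F-pure or Du Bois, then $e\le\big(\frac vc\big)^c\le2^d$.*

For $v=2d$, the general and Gorenstein F-pure bounds of [HW] grow roughly like $4^d$ and $2.6^d$. Our bound $2^d$ is attained. Theorem D follows from the next result, which is [HMTW, Conjecture 5.1].

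**Theorem E.** *Let $R$ be any Noetherian local ring of characteristic $p$ and dimension $d\geq 1$. Let $J$ be generated by a full system of parameters, let $\mathfrak a$ be $\mathfrak m$-primary, and put*
$$\theta=\liminf_{q\to\infty}\frac{\max\{n:\mathfrak a^n\not\subseteq J^{[q]}\}}q .$$
*Then $\theta^d\,e(\mathfrak a)\ge d^d\,e(J)$.*

**Sources of ideas.** Estimating the first normal Hilbert coefficient on the normalized blowup is Han's idea [Ha]. We carry it out with Frobenius and add a conductor term. Cutting down to a curve and using Koszul complexes on a blowup follow Helmke [He] and Park [Pa]. The convexity step in Theorem E comes from de Fernex–Ein–Mustaţă [dFEM] and the theory of Okounkov bodies. The new point there is to use one convex set for each extension of a monomial valuation.

## 2. Reductions and the conductor

An additive map $\phi$ is *$q^{-1}$-linear* if $\phi(a^qy)=a\phi(y)$. We use two standard facts. Such a map on a reduced ring preserves each minimal prime. If it preserves a radical ideal, it preserves each minimal prime of that ideal.

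Let $R$ be F-pure. Write $\widehat R=S/I$, where $S=k[[z_1,\dots,z_v]]$ has maximal ideal $\mathfrak n$. By Fedder's criterion [Fe], F-purity means $I^{[q]}:I\not\subseteq\mathfrak n^{[q]}$. Put
$$N_q=\max\{N:\mathfrak n^N(I^{[q]}:I)\not\subseteq\mathfrak n^{[q]}\},\qquad b=\lim N_q/q.$$
For F-finite rings this is the F-pure threshold of $\mathfrak m$ (see [DNS]). In general we take it as the definition.

The faithfully flat extension $S\to\bar k[[z]]$ preserves F-purity, the numbers $N_q$, the Hilbert function and the Cohen–Macaulay property. In particular the limit $b$ always exists. The extension also preserves $\tau$, since its fibers are Gorenstein and type is multiplicative under flat local maps. So for Theorem A we may assume that $R=S/I$ and $k=\bar k$.

For each $q$, choose $u\in I^{[q]}:I$ and $g_q\in\mathfrak n^{N_q}$ with $ug_q\notin\mathfrak n^{[q]}$. Some $q^{-1}$-linear map $\psi:S\to S$ has $\psi(ug_q)=1$. Then $\psi(u\,\cdot)$ induces a $q^{-1}$-linear map
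$$\phi_q:R\to R\quad\text{with}\quad\phi_q(g_q)=1,\quad g_q\in\mathfrak m^{N_q},\quad N_q/q\to b.\tag{3}$$
This is the only property of $b$ that we use. In particular, every argument below also works with $b$ replaced by $0$.

The maps (3) descend to the quotient of $R$ by the intersection of its $d$-dimensional minimal primes. This quotient has the same $e$ and $\tau$, and no larger $v$. We may therefore work in the following situation.

**Standard setting.** $R$ is complete, reduced and equidimensional, $k=\bar k$, and maps (3) are given. Let $L$ be the total ring of fractions of $R$, let $B$ be its normalization, and let $\mathfrak c=R:B$ be the conductor. Let $\Sigma$ be the set of height one primes of $R$ containing $\mathfrak c$. For $P\in\Sigma$ put $\delta_P=\ell_{R_P}(B_P/R_P)$.

Every $q^{-1}$-linear map on $R$ extends to $L$ by localization.

**Lemma 1.** *In the standard setting:*

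1. *Every $q^{-1}$-linear map $\phi:R\to R$ preserves $\mathfrak c$, and $\mathfrak c$ is a radical ideal of $B$.*
2. *For $P\in\Sigma$ we have $\mathfrak c_P=PR_P$ and $\delta_P=\operatorname{type}R_P\le c$.*

*Proof.* (1) For $a\in\mathfrak c$ and $y\in B$ we have $y\phi(a)=\phi(y^qa)\in R$. So $\phi(a)\in\mathfrak c$. If $a\in B$ and $a^q\in\mathfrak c$, then $a=\phi_q(g_qa^q)\in\mathfrak c$.

(2) The ideal $\mathfrak c$ is radical and contains a nonzerodivisor, so $\mathfrak c_P=PR_P$. As $R_P$ is not a discrete valuation ring,
$$B_P\subseteq R_P:PR_P=PR_P:PR_P\subseteq B_P.$$
Hence $\delta_P=\ell((R_P:PR_P)/R_P)=\operatorname{type}R_P$.

The ring $B_P$ is a product of principal ideal domains, so $PR_P=tB_P$ for a nonzerodivisor $t$. The embedding dimension of $R_P$ is therefore $\ell(tB_P/t^2B_P)=\delta_P+1$. Since $R_P$ is a quotient of a regular local ring of dimension $c+1$, we get $\delta_P\le c$. ∎

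Height one primes outside $\Sigma$ have regular local rings. Thus $\tau\le\max(1,c)$. If $d=1$ and $R$ is singular, then $e=\ell(B/\mathfrak mB)=\delta_{\mathfrak m}+1=\tau+1$, which proves (1). **In §§3–5 we assume $d\ge2$.**

## 3. Cutting down to a curve

Define $e_1$ by
$$\ell(R/\mathfrak m^{N+1})=e\binom{N+d}d-e_1\binom{N+d-1}{d-1}+\cdots\qquad(N\gg0).$$
Assume that $k$ is infinite. Let $\mathbf x=x_1,\dots,x_{d-1}$ be general elements of $\mathfrak m$. They form a superficial sequence, they are part of a minimal generating set of $\mathfrak m$, and their initial forms are filter-regular on $\operatorname{gr}_{\mathfrak m}R$. Consider the condition
$$\big((\mathbf x):\mathfrak m^\infty\big)\cap\mathfrak m^n\subseteq(\mathbf x).\tag{$*_n$}$$
It holds for all $n$ if $R$ is Cohen–Macaulay.

**Lemma 2.** *If $(*_n)$ holds, then $ne-e_1\le\binom{c+n}{c+1}$.*

*Proof.* For a superficial element $x$ and $N\gg0$, we have the standard formula
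$$\ell(R/(xR+\mathfrak m^N))=\ell(\mathfrak m^{N-1}/\mathfrak m^N)+\ell(0:x).$$
Apply it $d-1$ times. The one-dimensional ring $T=R/(\mathbf x)$ has multiplicity $e$, and $\ell(T/\mathfrak m^NT)\ge Ne-e_1$ for $N\gg0$.

By $(*_n)$, for $i\ge n$ the module $\mathfrak m^iT$ has no $\mathfrak m$-torsion. So it is Cohen–Macaulay of multiplicity $e$ and needs at most $e$ generators. Therefore
$$\ell(T/\mathfrak m^nT)\ge\ell(T/\mathfrak m^NT)-(N-n)e\ge ne-e_1.$$
Since $T$ has embedding dimension $c+1$, the left side is at most $\binom{c+n}{c+1}$. ∎

Let $Z$ be the blowup of $\mathfrak m$, with $\mathcal O(1)=\mathfrak m\mathcal O_Z$. Let $C\subset Z$ be the zero scheme of the sections $x_i$ of $\mathcal O(1)$.

**Lemma 3.** *The Koszul complex of these sections resolves $\mathcal O_C$. Every $f\in((\mathbf x):\mathfrak m^\infty)\cap\mathfrak m^n$, viewed as a section of $\mathcal O(n)$, vanishes on $C$.*

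*Proof.* It suffices to check at closed points of $C$. These lie on the exceptional divisor $\operatorname{Proj}\operatorname{gr}_{\mathfrak m}R$. Let $t\in\mathfrak m$ generate $\mathcal O(1)$ at such a point. By filter-regularity, $t,x_1/t,\dots,x_{d-1}/t$ is a regular sequence in the local ring. Hence the $x_i/t$ form a regular sequence, and $t$ is a nonzerodivisor on $\mathcal O_C$. A power of $t$ kills the image of $f/t^n$ in $\mathcal O_C$, so this image is zero. ∎

**Lemma 4.** *In the standard setting, $(*_n)$ holds for every positive integer $n>d-b-1$.*

*Proof.* Let $f$ be as in Lemma 3, and put $M=N_q+qn$. The section $g_qf^q$ of $\mathcal O(M)$ lies in the image sheaf of
$$(x_1^q,\dots,x_{d-1}^q):\mathcal O(M-q)^{d-1}\to\mathcal O(M).$$
The Koszul complex of the $x_i^q$ resolves this image sheaf by direct sums of the sheaves $\mathcal O(M-iq)$, for $1\le i\le d-1$. All these twists tend to infinity with $q$, because $b+n-(d-1)>0$.

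For $a\gg0$, the sheaf $\mathcal O(a)$ has no higher cohomology and $H^0(Z,\mathcal O(a))=\mathfrak m^a$. So for large $q$, taking global sections gives $g_qf^q\in(x_1^q,\dots,x_{d-1}^q)R$. Applying $\phi_q$ gives $f\in(\mathbf x)$. ∎

## 4. The first Hilbert coefficient

Work in the standard setting. Let $J=(x_1,\dots,x_d)$ be a minimal reduction of $\mathfrak m$, and put $A=k[[x_1,\dots,x_d]]\subseteq R$. Then $B$ is a finite torsion-free $A$-module of rank $e$. Write
$$\ell\big(B/\overline{J^{N+1}B}\big)=e\binom{N+d}d-\bar e_1\binom{N+d-1}{d-1}+\cdots\qquad(N\gg0).$$
The ring $B=\prod B_i$ is a product of complete normal local domains, and $\bar e_1=\sum_i\bar e_1(JB_i)$.

We use two published results about a parameter ideal $Q$ in a complete normal local domain $(B',\mathfrak n')$:

* $\bar e_1(Q)\ge0$ (Goto–Hong–Mandal [GHM]).
* If $\bar e_1(Q)=0$, then $B'$ is regular and $\mathfrak n'/Q$ is cyclic (Ma–Quy [MQ]). This is needed only for Theorem C.

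For a finite $R$-module $M$ of dimension at most $d-1$, put
$$\epsilon(M)=\lim_{N\to\infty}\frac{(d-1)!\,\ell(M/J^NM)}{N^{d-1}}.$$
Lemma 1 and the associativity formula give
$$\epsilon(B/R)=\sum_{P\in\Sigma}\delta_P\,e(R/P),\qquad\epsilon(B/\mathfrak c)=\sum_{P\in\Sigma}(\delta_P+1)\,e(R/P).\tag{4}$$
Since $\mathfrak m^N\subseteq\overline{J^NB}$, we have
$$\ell(R/\mathfrak m^N)\ge\ell\big(B/\overline{J^NB}\big)-\ell\big(B/(R+J^NB)\big).$$
Comparing coefficients of $N^{d-1}$ gives
$$e_1\le\bar e_1+\epsilon(B/R).\tag{5}$$

### Degrees on the normalized blowup

This subsection does not use the characteristic. Let $U$ be the blowup of the closed point of $\operatorname{Spec}A$, with exceptional divisor $E_0\cong\mathbb P^{d-1}$. The scheme $U$ is regular, $\operatorname{Pic}U\cong\mathbb Z$ is generated by $\mathcal O(1)=\mathcal O(-E_0)$, and $\omega_U=\mathcal O(1-d)$. Define the degree of a coherent sheaf $\mathcal F$ on $U$ by $\det\mathcal F\cong\mathcal O(\deg\mathcal F)$.

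Let $\pi:Y\to U$ be the normalization of $U$ in $L$. The map $\pi$ is finite, and $Y$ is the normalized blowup of $JB$. Put $\mathcal B=\pi_*\mathcal O_Y$.

For $N\gg0$, Serre vanishing gives
$$\overline{J^NB}/\overline{J^{N+1}B}=H^0(E_0,\mathcal B|_{E_0}(N)).$$
As $\mathcal B$ is torsion-free, $\mathcal B|_{E_0}$ has rank $e$ and degree $\deg\mathcal B$. Its Hilbert polynomial is therefore $e\binom{N+d-1}{d-1}+(\deg\mathcal B)\binom{N+d-2}{d-2}+\cdots$. Hence $\deg\mathcal B=-\bar e_1$.

For a Weil divisor $D$ on $Y$, let $\deg D\in\mathbb Z$ be the class of $\pi_*D$ in $\operatorname{Pic}U$. Comparing lengths in codimension one gives $\deg\pi_*\mathcal O_Y(D)=\deg\mathcal B+\deg D$. In particular, principal divisors have degree zero. There are two kinds of prime divisors on $Y$.

* The divisor corresponding to a height one prime $Q$ of $B$ has degree
$$[\kappa(Q):\kappa(Q\cap A)]\,e(A/Q\cap A)=\epsilon(B/Q)>0.$$
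* A divisor $E_j$ over $E_0$, with ramification index $r_j$ and residue degree $f_j$, has degree $-f_j$. We have $\sum_j r_jf_j=e$.

By finite duality, $\pi_*\omega_Y=\mathcal B^\vee\otimes\omega_U$. This sheaf has degree $\bar e_1-(d-1)e$. Thus
$$\deg K_Y=2\bar e_1-(d-1)e.\tag{6}$$

### The Frobenius estimate

**Proposition 5.** *In the standard setting,*
$$2\bar e_1+\epsilon(B/\mathfrak c)\ \le\ (d-1-b)e+\sum_jf_j\ \le\ (d-b)e.$$

*Proof.* Let $F$ be the $q$-th power Frobenius. We have $F^!\omega_U\cong\omega_U$, by base change from the blowup of $\mathbb A^d_k$. Hence $F^!\omega_Y\cong\omega_Y$, which gives the usual isomorphism
$$\mathcal Hom(F_*\mathcal O_Y,\mathcal O_Y)\cong F_*\mathcal O_Y((1-q)K_Y).$$
The map $\phi_q$ is nonzero on every factor of $L$, since $\phi_q(g_q)=1$. It is thus a rational section of this sheaf, with a divisor $G\sim(1-q)K_Y$.

We estimate the coefficients of $G$. Let $W$ be the local ring of a prime divisor, with uniformizer $t$ and valuation $w$. Let $\Phi$ generate $\operatorname{Hom}_W(F_*W,W)$ over $F_*W$, and write $\phi_q=\Phi(u\,\cdot)$. The coefficient of $G$ is $w(u)$.

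We have $\Phi(t^aW)\subseteq t^nW$ exactly when $\Phi(t^{a-qn}\,\cdot)$ preserves $W$, that is, when $a\ge qn$. Hence
$$\phi_q(t^aW)=t^{\lfloor(a+w(u))/q\rfloor}W.\tag{7}$$

Suppose first that $W=B_Q$. By Lemma 1, $\phi_q$ preserves $\mathfrak cW$. This ideal is $tW$ if $Q\supseteq\mathfrak c$, and $W$ otherwise. By (7), $w(u)\ge q-1$ in the first case and $w(u)\ge0$ in the second.

Suppose next that $W$ belongs to $E_j$. Then $w(g_q)\ge N_qr_j$ and $\phi_q(g_q)=1$. By (7), $w(u)\le q-1-N_qr_j$.

Adding these contributions gives
$$(1-q)\deg K_Y=\deg G\ge(q-1)\epsilon(B/\mathfrak c)-(q-1)\sum_jf_j+N_qe.$$
Divide by $q-1$, let $q\to\infty$, and use (6). The second inequality holds because $\sum f_j\le\sum r_jf_j=e$. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** By (4) and $\delta_P\le\tau$, we have $\epsilon(B/R)\le\frac\tau{\tau+1}\epsilon(B/\mathfrak c)$. Now (5) and Proposition 5 give
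$$e_1\ \le\ \bar e_1+\frac\tau{\tau+1}\epsilon(B/\mathfrak c)\ \le\ \frac\tau{\tau+1}(d-b)e-\frac{\tau-1}{\tau+1}\bar e_1\ \le\ \frac\tau{\tau+1}(d-b)e.$$
Lemmas 2 and 4 then give (2). Taking $n=d$ and using $b\ge0$ gives (1).

For sharpness, fix $d\ge2$ and $\tau\ge1$. We use the existence theorem for designs [Ke, GKLO]. Suppose $v$ is large and $d-i$ divides $(\tau+1)\binom{v-i}{d-1-i}$ for $0\le i\le d-2$. Then there is a family of $d$-subsets of $\{1,\dots,v\}$ such that every $(d-1)$-subset lies in exactly $\tau+1$ members. The divisibility conditions hold whenever $v\equiv d-2\pmod{d!}$.

The completed Stanley–Reisner ring of the complex with these facets is F-pure. Its multiplicity is the number of facets, $\frac{\tau+1}d\binom v{d-1}$. Its singularities in codimension one are unions of $\tau+1$ coordinate axes, which have type $\tau$. ∎

**Proof of Theorem B.** Let $o$ be the closed point. The completion of $R$ is normal, so (5) gives $e_1\le\bar e_1$. Pulling back $K_X+\Delta$ to $Y$ gives $K_Y+\Delta_Y\sim_{\mathbb Q}0$. The coefficients of $\Delta_Y$ are at most $1$ on the $E_j$ and nonnegative elsewhere. So
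$$\deg K_Y=-\deg\Delta_Y\le\sum f_j\le e.$$
By (6), $e_1\le de/2$. This step is as in [Ha]. By Lemma 2, it remains to prove $(*_d)$.

The variety $X$ is Du Bois [KK]. Let $E$ be the reduced exceptional divisor of $Z$. By [DB, Proposition 4.11],
$$R\Gamma(Z,\underline\Omega^0_{Z,E})\cong(\underline\Omega^0_{X,o})_o\cong\mathfrak m.$$
The natural map $\mathcal O(1)\to\underline\Omega^0_{Z,E}$ therefore gives a left inverse to $\mathfrak m\to R\Gamma(Z,\mathcal O(1))$ in the derived category.

Let $f\in((\mathbf x):\mathfrak m^\infty)\cap\mathfrak m^d$. Let $\mathcal K$ be the Koszul resolution of $\mathcal O_C(d)$. Its terms are direct sums of the sheaves $\mathcal O(d-i)\subseteq\mathcal O(1)$, for $0\le i\le d-1$. These inclusions define a map of complexes $\mathcal K\to K(\mathbf x;R)\otimes_R\mathcal O(1)$.

By Lemma 3, the class of $f$ in $\mathbb H^0(Z,\mathcal K)$ is zero. So its class in $H^0(K(\mathbf x;R)\otimes R\Gamma(Z,\mathcal O(1)))$ is zero. The left inverse shows that its class in $H_0(\mathbf x;\mathfrak m)=\mathfrak m/\mathbf x\mathfrak m$ is zero. Hence $f\in(\mathbf x)$. ∎

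## 6. Proof of Theorem C

The displayed ring is reduced and has $\binom vd$ smooth components of dimension $d$, so its multiplicity is $\binom vd$.

Conversely, write $R=S/I$ and suppose $e=\binom vd$. For any minimal reduction $J$, the proof of [HW, Theorem 3.2] shows that $\overline{\mathfrak m^{d+1}}\subseteq J$. Lift the generators of $J$ to $S$. Then
$$e\le\ell(R/J)\le\ell(S/(J+\mathfrak n^{d+1}))=\binom vd.$$
So $R$ is Cohen–Macaulay, we are in the standard setting, and
$$R/J=S/(J+\mathfrak n^{d+1}).\tag{8}$$

We use induction on $d$. If $d=1$, then $B=\prod k[[t_i]]$, and Lemma 1 shows that $\mathfrak m=\mathfrak c=\prod t_ik[[t_i]]$. So $R$ is the ring of $v$ coordinate axes. Now let $d\ge2$.

**Step 1: equality in the estimates.** Use Lemmas 2 and 4 with $n=d$, Proposition 5 with $b$ replaced by $0$, and the bound $\delta_P\le c$. They give
$$\frac{c}{c+1}de=de-\binom v{d-1}\le e_1\le\bar e_1+\epsilon(B/R)\le\bar e_1+\frac c{c+1}\epsilon(B/\mathfrak c)\le\frac c{c+1}de-\frac{c-1}{c+1}\bar e_1.$$
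Since $c\ge2$ and $\bar e_1\ge0$, we get $\bar e_1=0$ and equality throughout. Hence all $r_j=1$, all $\delta_P=c$, and $\epsilon(B/\mathfrak c)=de$.

By (4), the ring $R_1=R/\bigcap_{P\in\Sigma}P$ has dimension $d-1$ and multiplicity $de/(c+1)=\binom v{d-1}$. It is F-pure by Lemma 1(1). By the Huneke–Watanabe bound, its embedding dimension must be $v$. By induction we can choose coordinates $z_1,\dots,z_v$ of $S$ in which the primes of $\Sigma$ define exactly the coordinate $(d-1)$-planes.

**Step 2: the components are smooth.** Each $\bar e_1(JB_i)$ is zero. By [MQ], $B_i$ is regular and $JB_i=(t_1,\dots,t_{d-1},t_d^m)$ for some regular parameters $t_1,\dots,t_d$. The monomial valuation with weights $(m,\dots,m,1)$ defines one of the divisors $E_j$, and it has $r_j=m$. So $m=1$.

Thus $R\to B_i$ is surjective. The components $X_i=\operatorname{Spec}B_i$ of $\operatorname{Spec}R$ are smooth, and there are $e=\binom vd$ of them.

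**Step 3: the conductor.** Since $R$ is Cohen–Macaulay, $\mathfrak c\cong\operatorname{Hom}_R(B,R)$ satisfies $(S_2)$. So $\mathfrak c$ defines a reduced divisor on each $X_i$, and this divisor is a union of coordinate $(d-1)$-planes.

A smooth $d$-dimensional germ contains at most $d$ coordinate axes, and hence at most $d$ such planes. As $\epsilon(B/\mathfrak c)=de$, each $X_i$ contains exactly $d$ of them. They are the coordinate hyperplanes of a coordinate $d$-plane, indexed by a $d$-subset $\sigma_i$. Writing $z^\sigma=\prod_{j\in\sigma}z_j$, we obtain
$$B_i=k[[z_j:j\in\sigma_i]],\qquad\mathfrak cB_i=z^{\sigma_i}B_i,\qquad z_j\in z^{\sigma_i}B_i\ \text{ for } j\notin\sigma_i.\tag{9}$$

**Step 4: every $d$-subset occurs once.** Suppose a $d$-subset $\sigma$ differs from all $\sigma_i$. By (9), $z^\sigma$ has order at least $d+1$ in each $B_i$. So $z^\sigma\in\mathfrak m^{d+1}B\cap R\subseteq\overline{\mathfrak m^{d+1}}$, and $z^\sigma$ lies in every minimal reduction $J$. This contradicts (8) when $J$ is generated by general linear forms in the $z_j$. As there are $\binom vd$ components, every $d$-subset occurs exactly once.

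**Step 5: gluing.** By (9), $R$ is the preimage in $\prod_\sigma k[[z_j:j\in\sigma]]$ of the image of the natural map
$$S\to\prod_\sigma k[[z_j:j\in\sigma]]/(z^\sigma).$$
The Stanley–Reisner ring in the theorem has the same description. ∎

## 7. Proof of Theorem E

Fix $s>\theta$. For infinitely many $q$,
$$\mathfrak a^n\subseteq J^{[q]}\quad\text{for all }n\ge sq.\tag{10}$$
It suffices to deduce $e(\mathfrak a)\ge(d/s)^de(J)$ from (10). Condition (10) passes to $\widehat R/P$ for every $d$-dimensional minimal prime $P$ of $\widehat R$. By the associativity formula, we may assume that $R$ is a complete domain.

Write $J=(x_1,\dots,x_d)$. Choose a coefficient field $k$ and put $A=k[[x_1,\dots,x_d]]\subseteq R$. Let $K\subseteq L$ be the fraction fields of $A\subseteq R$. Then $\mu:=[L:K]=e(J)$.

Choose positive real numbers $\lambda_1,\dots,\lambda_d$ that are linearly independent over $\mathbb Q$. Order $\mathbb Q^d$ totally by the weight $|\alpha|=\sum\lambda_l\alpha_l$. Let $w:K^\times\to\mathbb Z^d$ be the valuation sending a power series to its smallest exponent. It has rank one. Let $w_1,\dots,w_r:L^\times\to\mathbb Q^d$ be its extensions to $L$, and put
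$$\nu(g)=\min_iw_i(g).$$
Then $\nu(g^n)=n\nu(g)$ for $n\geq1$, and $\nu(ag)=w(a)+\nu(g)$ for $a\in K^\times$.

Let $0\neq g\in R$ have characteristic polynomial $T^\mu+a_1T^{\mu-1}+\dots+a_\mu$. Its coefficients lie in $A$. The Newton polygon gives
$$\nu(g)=\min_j\,w(a_j)/j.\tag{11}$$
In particular, all coordinates of $\nu(g)$ are nonnegative.

### Step 1: an orthogonal basis

Form the associated graded rings $\operatorname{gr}_\nu L$ and $\operatorname{gr}_{w_i}L$, graded by $\mathbb Q^d$. The natural map
$$\operatorname{gr}_\nu L\to\prod_i\operatorname{gr}_{w_i}L$$
is injective by the definition of $\nu$. It is surjective by weak approximation, since the $w_i$ are inequivalent valuations of rank one.

Every nonzero homogeneous element of $\operatorname{gr}_wK=k[X_1^{\pm1},\dots,X_d^{\pm1}]$ is a unit. So each $\operatorname{gr}_{w_i}L$ has a homogeneous basis over this ring. The union of these bases is a basis of $\operatorname{gr}_\nu L$. Lift it to elements $\beta_j\in L$, and let $i(j)$ be the index of the factor from which $\beta_j$ comes. After multiplying by elements of $A$, we may assume $\beta_j\in R$.

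Let $g=\sum a_j\beta_j$ be a finite sum with $a_j\in K$ not all zero. Linear independence of the initial forms shows that $g\ne0$ and
$$\nu(g)=\min_j\big(w(a_j)+\nu(\beta_j)\big),\qquad w_{i(j)}(g)=\nu(g)\ \text{ if $j$ attains this minimum}.\tag{12}$$
So the number $\mu'$ of the $\beta_j$ is at most $\mu$.

We claim that $\mu'=\mu$. Put $R_t=\{g\in R:|\nu(g)|\ge t\}$. The degree $\gamma$ part of $\operatorname{gr}_\nu L$ has dimension $\#\{j:\gamma-\nu(\beta_j)\in\mathbb Z^d\}$. Values of elements of $R$ lie in the nonnegative orthant. Counting lattice points in a simplex gives
$$\ell(R/R_t)\le\frac{\mu'\,t^d}{d!\,\lambda_1\cdots\lambda_d}+o(t^d).\tag{13}$$

Now fix a large $t$. Put $n_l=\lfloor t/\lambda_l\rfloor$ and $Q=(x_1^{n_1},\dots,x_d^{n_d})A$. Let $g\in R_{Nt}$. By (11), every exponent $\alpha$ in the $j$-th coefficient of its characteristic polynomial satisfies
$$\sum_l\alpha_l/n_l\ge|\alpha|/t\ge jN.$$
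So that coefficient lies in $\overline{Q^{jN}}$, and hence $g\in\overline{Q^NR}$.

By Rees's theorem on analytically unramified rings [HS, Theorem 9.1.2], $\overline{Q^NR}\subseteq Q^{N-N_0}R$ for some fixed $N_0$ and all $N\geq N_0$. Therefore
$$\ell(R/R_{Nt})\ge\mu\,n_1\cdots n_d\,N^d/d!+o(N^d).$$
Comparing with (13) gives $\mu'\ge\mu\prod_l(n_l\lambda_l/t)$. Letting $t\to\infty$ proves the claim. Thus $\beta_1,\dots,\beta_\mu$ is a basis of $L$ over $K$.

### Step 2: values avoid a box

Write $\|\gamma\|$ for the largest coordinate of $\gamma$. Choose $0\ne h\in A$ with $hR\subseteq\bigoplus_jA\beta_j$.

If $0\ne g\in J^{[q]}$, then $hg=\sum a_j\beta_j$ with all $a_j\in(x_1^q,\dots,x_d^q)A$. By (12), $\nu(g)+w(h)=w(a_j)+\nu(\beta_j)$ for some $j$. The right side has a coordinate that is at least $q$. So
$$\|\nu(g)\|\ge q-\|w(h)\|.$$

Now let $0\ne g\in\mathfrak a^n$, with $n\ge1$. For $q$ as in (10), apply this inequality to $g^{\lceil sq/n\rceil}\in J^{[q]}$. Letting $q\to\infty$ gives
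$$\|\nu(g)\|\ge n/s.\tag{14}$$

### Step 3: convexity

For each $i$ put
$$\Gamma_i=\{\nu(g)/n:\ n\ge1,\ 0\ne g\in\mathfrak a^n,\ w_i(g)=\nu(g)\}\subset\mathbb R^d.$$
If $w_i(g)=\nu(g)$ and $w_i(g')=\nu(g')$, then $w_i(gg')=\nu(gg')=\nu(g)+\nu(g')$. Taking products of powers shows that $\Gamma_i$ is closed under rational convex combinations. So its closure is convex. It contains a positive multiple of each coordinate vector, since $\mathfrak a$ contains a power of each $x_l$.

By (14), the closure of $\Gamma_i$ misses the open convex set $\{\gamma\in\mathbb R^d:\gamma_l<1/s\text{ for all }l\}$. A separating hyperplane gives a linear form $\Lambda_i(\gamma)=\sum_lu_{il}\gamma_l$ with
$$u_{il}\ge0,\qquad\sum_lu_{il}=s,\qquad\Lambda_i\ge1\ \text{ on }\Gamma_i.$$
The points of $\Gamma_i$ on the coordinate axes force $u_{il}>0$. By the inequality of arithmetic and geometric means, $\prod_lu_{il}\le(s/d)^d$.

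### Step 4: counting

Consider the elements
$$x^\alpha\beta_j\qquad\text{with }1\le j\le\mu,\quad\alpha\in\mathbb N^d,\quad\Lambda_{i(j)}(\alpha+\nu(\beta_j))<n.$$
Let $g$ be a nontrivial $k$-linear combination of them. By (12), there is an $i$ with $w_i(g)=\nu(g)$ and $\Lambda_i(\nu(g))<n$. Hence $g\notin\mathfrak a^n$, by Step 3.

So these elements are linearly independent in $R/\mathfrak a^n$. Counting them gives
$$\ell(R/\mathfrak a^n)\ \ge\ \sum_{j=1}^\mu\frac{n^d}{d!\prod_lu_{i(j)l}}+o(n^d)\ \ge\ \mu\Big(\frac ds\Big)^d\frac{n^d}{d!}+o(n^d).$$
Thus $e(\mathfrak a)\ge(d/s)^de(J)$. ∎

## 8. Proof of Theorem D

The deduction follows the one proposed in [HMTW, §5].

**Corollary 6.** *Let $T$ be an Artinian local complete intersection containing a field, with embedding dimension $c\ge1$. If $\mathfrak m_T^{N+1}=0$, then*
$$\ell(T)\le(1+N/c)^c\le2^N.$$

*Proof.* Write $T=k[[y_1,\dots,y_c]]/(\mathbf f)$, where $\mathbf f=f_1,\dots,f_c$, and put $\mathfrak n=(y_1,\dots,y_c)$. In characteristic $p$, the pigeonhole principle gives
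$$\mathfrak n^{(N+c)q}\subseteq(\mathfrak n^{N+1})^{[q]}\subseteq(\mathbf f)^{[q]}.$$
Apply Theorem E in the power series ring, with $\mathfrak a=\mathfrak n$ and $J=(\mathbf f)$. It gives $(N+c)^c\ge c^c\,\ell(T)$.

In characteristic $0$, Nakayama's lemma lets us truncate the $f_i$ modulo $\mathfrak n^{N+2}$ without changing the ideal. The containment $\mathfrak n^{N+1}\subseteq(\mathbf f)+\mathfrak n^{N+2}$ and the colength of $(\mathbf f)+\mathfrak n^{N+2}$ are determined by the ranks of finitely many matrices in the coefficients of the $f_i$. Specialize the coefficients to a finite field so that these ranks are preserved. By Nakayama's lemma, the specialized ideal still contains $\mathfrak n^{N+1}$ and has colength $\ell(T)$. The argument above now applies.

For the second inequality, write $f_i=\sum_ja_{ij}y_j$ with $a_{ij}\in\mathfrak n$. The determinant $\det(a_{ij})\in\mathfrak n^c$ generates the socle of $T$, so $c\le N$. Finally, $1+t\le2^t$ for $t\ge1$. ∎

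**Proof of Theorem D.** If $k$ is finite, pass to $R[t]_{\mathfrak m[t]}$. This preserves the hypotheses; see [Ve] for F-rationality. Let $J$ be a minimal reduction of $\mathfrak m$. Then $R/J$ is an Artinian complete intersection of length $e$ and embedding dimension $c$.

In case (1), $\mathfrak m^d\subseteq J$ by [HW, Theorem 3.2(1)]. In case (2), $\mathfrak m^{d+1}\subseteq\overline{J^{d+1}}\subseteq J$. This is proved in [HW, Theorem 3.2(2)] for F-pure rings and in [MMRS, Corollary B] for Du Bois rings. Apply Corollary 6 with $N=d-1$ or $N=d$. ∎

The bound $(v/c)^c$ is attained whenever $v/c\ge2$ is an integer: take $c$ squarefree monomials of degree $v/c$ in disjoint sets of variables. The bound $((v-1)/c)^c$ is attained in characteristic $0$ whenever $(v-1)/c\ge2$ is an integer: take $c$ general forms of that degree. They define a graded isolated singularity with $a$-invariant $-1$, which is rational.
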